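\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Question}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\p{\partial}
\def\eps{\epsilon}
\def\om{\omega}
\def\A{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\X{\langle X\rangle}
\def\ls{\lesssim}
\def\dive{\operatorname{div}}
\title[Nonradiative Solutions]{A Rigidity Theorem For Nonradiative Solutions Of The Energy Critical Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

We show that a global bounded solution of the focusing energy critical wave equation in $\R^3$ which emits no radiation is a single solitary wave, provided its data do not decay as fast as $|x|^{-3}$. This carries a theorem of Duyckaerts, Kenig and Merle over to solutions with no symmetry. The interest of the problem is that an elastic collision of solitons is a nonradiative solution. Proving that collisions produce dispersion is singled out in \cite{djkm} as the main challenge in the study of multi-solitons.

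The equation is
\begin{gather}
\Box u=(\p_t^2-\Delta)u=u^5\quad\text{on }\R\times\R^3.\label{eq}
\end{gather}
By a solution we mean a real function $u\in L^5_{\rm loc}L^{10}$ such that $(u,\p_tu)$ is continuous and bounded from $\R$ to $\dot H^1\times L^2$. A solitary wave $Q_\beta$ is the Lorentz transform, with velocity $|\beta|<1$, of a stationary solution $Q\in\dot H^1$, possibly zero. The basic examples are the ground states $\pm\lambda^{-1/2}W(x/\lambda)$, $W=(1+|x|^2/3)^{-1/2}$. With $\p=(\p_t,\nabla)$, a solution is nonradiative if
\begin{gather}
\lim_{t\to\pm\infty}\int_{|x|>|t|-A}|\p u(t,x)|^2dx=0\quad\text{for every }A\in\R.\label{nonrad}
\end{gather}

The radial case was settled in \cite{dkm1}:
\begin{thm}
A radial nonradiative solution is zero or a ground state.
\end{thm}
For radial solutions in other dimensions see \cite{dkm2,cdkm}. The radial proof classifies solutions outside a large cone. This cannot suffice in general, because C\^ote and Laurent \cite{cl} found an infinite dimensional family of solutions which are nonradiative there.

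Without symmetry, rigidity is known for solutions which are compact modulo translations and dilations. This is due to Chen, Holmer and Shen \cite{chs1}, and under a nondegeneracy assumption to \cite{dkm3}. Compactly supported data are studied in \cite{lry}. In dimension five, Martel and Merle \cite{mm1,mm2} proved inelasticity for multi-solitons made of ground states with distinct velocities, under a non-vanishing condition. We shall use the following case of \cite[Theorem 2.4]{chs1}, which refines \cite{djkm}.
\begin{thm}\label{res}
Let $u$ be nonradiative. There is a finite set ${\mathcal B}\subset\{|\beta|<1\}$ such that every sequence $t_n\to\pm\infty$ has a subsequence along which
\begin{gather*}
(u,\p_tu)(t_n,x)=\sum_{i=1}^I\big(\lambda_{i,n}^{-1/2}Q^i_{\beta^i},\lambda_{i,n}^{-3/2}\p_tQ^i_{\beta^i}\big)\Big(0,\frac{x-y_{i,n}}{\lambda_{i,n}}\Big)+o(1)\quad\text{in }\dot H^1\times L^2.
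\end{gather*}
Here $Q^i\ne0$, $\beta^i\in{\mathcal B}$, $\lambda_{i,n}/t_n\to0$, $y_{i,n}/t_n\to\beta^i$, and for $i\neq j$, $\lambda_{i,n}/\lambda_{j,n}+\lambda_{j,n}/\lambda_{i,n}+|y_{i,n}-y_{j,n}|/\lambda_{i,n}\to\infty$.
\end{thm}

There may be several profiles. Multi-solitons are constructed in \cite{kadar}, and \cite{chs2} contains a concentrating tower with no radiation in one time direction. We are concerned with
\begin{conj}\label{quest}
Is every nonradiative solution of \eqref{eq} a solitary wave?
\end{conj}
The answer is yes, except possibly for rapidly decaying data:
\begin{thm}\label{main}
If $u$ is nonradiative and
\begin{gather}
\sup_{R>1}R^5\int_{|x|>R}|\p u(0,x)|^2dx=\infty,\label{tail}
\end{gather}
then $u$ is a solitary wave.
\end{thm}
Nothing is assumed about the number, shapes, velocities or scales of the profiles. Condition \eqref{tail} holds for data with a Coulomb tail $|x|^{-1}$ or a dipole tail $|x|^{-2}$. A stationary solution satisfies it unless its Kelvin transform vanishes to second order at the origin. We do not answer Question \ref{quest} when \eqref{tail} fails; the case that remains is described at the end of the paper.

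We expand $u$ at infinity in multipoles carried by the lines $x=\beta t$, and show that two such multipoles must radiate when they interact. That the interaction of tails is a source of inelasticity is the idea of \cite{mm1}. Section 2 adapts the incoming and outgoing decompositions of Enss \cite{enss} and Tao \cite{tao}. Section 3 uses the scaling method of Simon \cite{simon}, and Section 4 a variant of the Morawetz estimate of \cite{djkm}. Section 6 uses Picard--Lefschetz theory \cite{pham}, in the spirit of Aks' theorem \cite{aks}.

\section{Regularity Estimates}

From now on $u\neq0$ is nonradiative and ${\mathcal B}=\{\beta_1,\dots,\beta_J\}$. Fix $\beta_*$ with $\max|\beta_j|<\beta_*<1$. We write $X=(t,x)$ and $\X=1+|X|$, with the Euclidean norm. Let $L_j=\{x=\beta_jt\}$ and $L=\bigcup L_j$, and let $d(X)$ be the distance to $L$. The coordinates in the rest frame of $L_j$ are $(t_j,x_j)$, and $r_j=|x_j|$.

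We first show that $u$ is smooth at the scale on which its energy is small. Set
\begin{gather*}
e=|\p u|^2+u^6+\sum_j(1+|x-\beta_jt|)^{-4},\qquad E(X,r)=\int_{|y-x|<r}e(t,y)\,dy\le E_0.
\end{gather*}
Each profile, and each term of the last sum, contributes at least some $m_0>0$ to $\int e\,dx$.

\begin{lemma}\label{transport}
Let $X_n=(t_n,x_n)$ and $D_n=o(\langle X_n\rangle)$. Along a subsequence there are $\beta\in{\mathcal B}$ and a measure $\mu$ such that, whenever $s_n\to s$, the measures $D_n^3e(t_n+D_ns_n,x_n+D_ny)dy$ converge to the translate of $\mu$ by $\beta s$. The atoms of $\mu$ have mass at least $m_0$. Moreover $\mu=0$ unless $|t_n|\to\infty$ and $x_n/t_n\to\beta$.
\end{lemma}
\begin{proof}
The last two assertions follow from Theorem \ref{res} and continuity in time. Theorem \ref{res} also gives $(\p_t+\beta\cdot\nabla)u\to0$ in $L^2(|x-\beta t|<\delta|t|)$ for small $\delta$. So the rescaled solutions converge weakly to a solitary wave $U$ with velocity $\beta$.

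Consider the energy density $\frac12|\p u|^2-\frac16u^6$, its flux $-u_t\nabla u$, and $|\p u|^2+u^6$. Recall that $\int\p_iQ\p_jQ=\frac13\delta_{ij}\int Q^6$. By Theorem \ref{res}, their limits at time $s$ are the corresponding quantities for $U$ plus $\nu_s$, $\beta\nu_s$ and $c_\beta\nu_s$, with $\nu_s$ atomic. Conservation of energy gives $(\p_s+\beta\cdot\nabla)\nu_s=0$.
\end{proof}

Fix a small $\eps_0\ll m_0$, let $\eps_k=(k+1)\eps_0$, and choose $N$ with $\eps_N>E_0$. Define
\begin{gather*}
\rho_k(X)=\min\big(\X,\ \inf\{r+|X-Y|:\ E(Y,r)\ge\eps_k\}\big),\qquad\rho=\rho_1.
\end{gather*}
These functions are $1$-Lipschitz, $0<\rho_1\le\dots\le\rho_N=\X$, and $\rho\ls1+d$. By Lemma \ref{transport}, $\rho\approx\X$ in closed cones which meet $L$ only at $0$. The balls $B(Y,c\rho(Y))$, with $c$ small, will be called Whitney balls. Two points are called separated if $|x-x'|\ge\beta_*|t-t'|$.

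\begin{lemma}\label{geom}
(a) There is $K$ such that if $Y,Y'$ are separated, $k<N$ and $\rho_k(Y)+\rho(Y')\le|Y-Y'|/K$, then $\rho_{k+1}(Y)\le K|Y-Y'|$.

(b) The part of $\{\rho\le r\}$ within distance $O(r)$ of a light cone, or of a plane $t=\text{const}$, is covered by $O(1)$ balls of radius $r$.
\end{lemma}
\begin{proof}
Take sequences of pairwise separated points $Y^1_n,\dots,Y^p_n$ with diameter $D_n=o(\langle Y_n^1\rangle)$. Suppose $E(Y_n^i,r_n)\ge a_i$, where $r_n$ is negligible compared with their mutual distances. Then
\begin{gather}
\liminf E(Y_n^1,3D_n)\ge\textstyle\sum a_i.\label{add}
\end{gather}
Indeed, by induction on $p$, each group of points with mutual distances $o(D_n)$ can be replaced by one of its members. Lemma \ref{transport} then gives one atom for each point. The atoms are distinct because separated points do not lie on a line with velocity $\beta$.

Since $\eps_k+\eps_1>\eps_{k+1}$, (a) follows from \eqref{add} by contradiction. If (b) failed, for every $p$ there would be $p$ sequences of pairwise separated points with $\rho\le r$ and mutual distances $\gg r$. At most one has $\langle Y\rangle=O(r)$. Each of the others converges in direction to one of the $2J$ half-lines of $L$. Separated points with the same limiting direction satisfy $|Y-Y'|=o(\langle Y\rangle)$. So \eqref{add} gives $p\le1+2JE_0/\eps_1$.
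\end{proof}

Let $G_\pm$ be the retarded and advanced fundamental solutions. Testing against free waves with compactly supported data, and using \eqref{nonrad} and Huygens' principle, we get
\begin{gather}
u=G_+u^5=G_-u^5.\label{duh}
\end{gather}
The next proof shows that these integrals converge absolutely.

\begin{lemma}\label{point}
$|u|\ls\rho^{-1/2}$.
\end{lemma}
\begin{proof}
On a Whitney ball $u$ agrees with a small global solution $\tilde u$. Its trace on a backward cone with vertex $(t,x)$, as a function of the space variable $y$, is small in $\dot H^1(\R^3)$. By the Sobolev, Hardy and trace inequalities,
\begin{gather}
\int\tilde u^6dy+\int\frac{\tilde u^4}{|y-x|}dy+\sup_R\int_{|y-x|=R}\tilde u^4dS\quad\text{is small.}\label{trace}
\end{gather}
Fix $X$. Truncate its backward solid cone at a time $t_0$, at distance $\approx\rho(X)$ from $X$, so that it lies well inside the Whitney ball of $X$. There write $u=f+Tu$, with $Tz=G_+(1_{t>t_0}u^4z)$ and $f=G_+(1_{t<t_0}u^5)$.

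By \eqref{trace}, the Whitney ball of $X$ contributes $O((t-t_0)^{-1/2})$ to $f$. Outside it, a Whitney ball of radius $r$ contributes $O(r^{1/2}/(r+\rho(X)))$. So $|f|\ls(t-t_0)^{-1/2}$ by Lemma \ref{geom}(b). The operator $T$ is a contraction on $L^5L^{10}$ by the Strichartz estimate, and on $(t-t_0)^{-1/2}L^\infty$ by \eqref{trace}. Hence $u=\sum T^nf$ obeys the same bound as $f$.
\end{proof}

A weight $w>0$ is temperate if $w(X)/w(Y)\le C(2+|X-Y|/\min(\rho(X),\rho(Y)))^A$. We shall apply the next result to
\begin{gather}
(z,p)=(u,\tfrac12),\quad(\p_{t_1}u,\tfrac32),\quad(u-S,\tfrac12),\label{zs}
\end{gather}
where $S$ is a ground state centered on $L_1$ and traveling along it.

\begin{prop}\label{smooth}
(a) $u$ is smooth and $|\p^\alpha u|\ls\rho^{-1/2-|\alpha|}$.

(b) Let $z$ be as in \eqref{zs}. If $w$ is temperate, $w/\rho^p$ is bounded and $|z|\le1/w$, then $|\p^\alpha z|\le C_\alpha\rho^{-|\alpha|}/w$. The constant depends on $w$ only through $A$ and $C$.
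\end{prop}
\begin{proof}
For (a) take $z=u$ and $w=\rho^{1/2}$. For (b) we may use (a), so $\Box z=Vz$ with $|\p^\alpha V|\ls\rho^{-2-|\alpha|}$.

{\it Step 1. Reduction.} Let $\tilde\rho\approx\rho$ be a smooth regularization. Let $\phi$ vanish near $0$ and equal $1$ near $\infty$. Put $z_\om=P_\om(\phi(\om\tilde\rho)z)$, where $P_\om$ are the Littlewood--Paley projections on $\R^4$. We estimate $z_\om$ where $\om\rho\ge1$, and discard errors which are $O((\om\rho)^{-\infty}/w)$. Since the fifth power of the low frequency part of $u$ has low frequency, we have locally, in both cases,
\begin{gather}
\Box z_\om=P_\om\Big(V_\om\sum_{\om'\ge c\om}z_{\om'}\Big),\qquad|V_\om|\ls\rho^{-2}.\label{para}
\end{gather}

Write $w=\rho^{1/2}w_0$. For $r\geq\rho(X)$ let $w_0(X,r)$ be the value of $w_0$ at a point of $B(X,r)$ where $\rho\approx r$. Such points exist by Lemma \ref{geom}(b), and they give comparable values. Set $s_k=8^{-k}s$ and
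\begin{gather*}
W_\om=\rho^{1/2}\min_{1\le k\le N}W_{\om,k},\qquad W_{\om,k}(X)=w_0(X,\rho_k(X))\,(\om\rho_k(X))^{s_k}.
\end{gather*}
In case (a), $s\ge0$ is arbitrary. In case (b), $s_N$ must exceed the temperance exponent of $w_0$. Then $w(\om\rho)^{s_N}\ls W_\om\ls w(\om\rho)^{s_1}$. We claim that for $M\ge1$,
\begin{gather}
|z_\om|\le M/W_\om\ \text{ for all }\om\quad\Longrightarrow\quad|z_\om|\ls M(\om\rho)^{-\delta}/W_\om,\label{gain}
\end{gather}
with $\delta>0$ locally uniform in $s$. When $s=0$ the sum in \eqref{para} is bounded directly by Lemma \ref{point}.

In case (a), \eqref{gain} improves $s$ to $s+8\delta$, and we iterate from $s=0$. In case (b), $M=1+\sup W_\om|z_\om|$ is finite by (a). We use \eqref{gain} where $\om\rho$ is large and $|z|\le1/w$ elsewhere, and get $M\le C+M/2$. It remains to prove \eqref{gain}, with $M=1$ say.

{\it Step 2. Choice of half-lines.} Fix $X$ and write $\rho=\rho(X)$, $D=|Y-X|$. On each null line through $X$ we can select a half-line with the following property. For $Y$ in a conic neighborhood of it, of uniform size, with $D\ge\rho/2$, and for each $k$,
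\begin{gather}
\text{either }\rho_k(Y)\gtrsim D,\quad\text{or }k<N\text{ and }\rho_{k+1}(X)\ls D.\label{alt}
\end{gather}
If $\rho\ge c\X$, the second alternative holds for all $k<N$, and we take a half-line along which $|Y|$ increases. Otherwise $X$ is close to $L$ in direction, so $\rho_N(Y)\gtrsim D$ on both halves. For $D\ge2K\rho$, \eqref{alt} follows from Lemma \ref{geom}(a). For $D\le2K\rho$ let $k_0<N$ be the largest index with $\rho_{k_0}(X)\le6K^2\rho$. The second alternative holds for $k<k_0$. If both neighborhoods contained points with $\rho_{k_0}\le\rho/4K$, Lemma \ref{geom}(a) would give $\rho_{k_0+1}(X)\le6K^2\rho$. So on one of them the first alternative holds for all $k\ge k_0$.

Let $\sigma=\om^{-1}(\om D)^{1/4}$. For $Y$ as in \eqref{alt},
\begin{gather}
\rho(Y)\gtrsim\sigma\quad\Longrightarrow\quad W_\om(Y)\gtrsim(\rho(Y)/\rho)^{1/2}W_\om(X).\label{mono}
\end{gather}
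Indeed, under the first alternative, either $\rho_k(Y)\approx\rho_k(X)$ or $\rho_k(Y)\approx D\gtrsim\rho_k(X)$. Thus $W_{\om,k}(Y)\gtrsim W_{\om,k}(X)$. Under the second, $(\om\rho_k(Y))^{s_k}\gtrsim(\om D)^{2s_{k+1}}$, and all the radii involved lie between $1/\om$ and $CD$. Thus $W_{\om,k}(Y)\gtrsim W_{\om,k+1}(X)$.

{\it Step 3. The representation formula.} By \eqref{duh}, $z_\om=G_\pm\Box z_\om$. The part removed by the cutoff does not affect this, since its support meets each light cone in a compact set. Hence $z_\om={\mathcal K}*\Box z_\om$, where
\begin{gather*}
{\mathcal K}=\tilde P_\om\big(aG_++(1-a)G_-\big).
\end{gather*}
Here $\tilde P_\om P_\om=P_\om$, and $a$ is an even Fourier multiplier of degree zero which selects the half-lines of Step 2. By stationary phase,
\begin{gather*}
|\p^\alpha{\mathcal K}(t,x)|\ls\om^{2+|\alpha|}\langle\om x\rangle^{-1}\langle\om(|t|-|x|)\rangle^{-\infty}.
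\end{gather*}
Also $\Box{\mathcal K}$ is rapidly decreasing at scale $1/\om$, and so is ${\mathcal K}$ outside the selected directions. We may therefore restrict attention to points $Y$ with $D\le\rho/2$, or satisfying \eqref{alt} and lying within $\sigma$ of the cone of $X$.

Let $\chi(Y)=1-\phi(\tilde\rho(Y)/\sigma)$ for $D\ge\rho/2$, and $\chi=0$ otherwise. In the term containing $\chi$ integrate by parts, to get $\int\Box(\chi{\mathcal K})z_\om$. By Lemma \ref{geom}(b), for each dyadic $D$ this is an integral over $O(1)$ balls of radius $\sigma$, at points where $\rho(Y)\approx\sigma$. By \eqref{mono} the total is at most
\begin{gather*}
\frac C{W_\om(X)}\sum_D\frac{\om\sigma^2}D\Big(\frac\rho\sigma\Big)^{1/2}\ls\frac{(\om\rho)^{-1/8}}{W_\om(X)}.
\end{gather*}
In the term containing $1-\chi$ use \eqref{para} and \eqref{mono}. A Whitney ball of radius $r$ at distance $D$ contributes $O((r\rho)^{1/2}(D+\rho)^{-1}/W_\om(X))$. Summing by Lemma \ref{geom}(b), we find for $1\le\Lambda\le(\om\rho)^{1/8}$
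\begin{gather}
z_\om={\mathcal K}*(1_{\mathcal N}\Box z_\om)+O(\Lambda^{-1/2}/W_\om),\quad{\mathcal N}=\{D\le\Lambda\rho,\ \rho(Y)\ge\rho/\Lambda\}.\label{near}
\end{gather}
This holds, with the same ${\mathcal K}$, on a ball of radius $\approx\rho$ about $X$.

The restriction of ${\mathcal K}$ to $B(0,2\Lambda\rho)$ has $L^2$ norm $O((\Lambda\om\rho)^{1/2})$. After a smooth cutoff, convolution with it has norm $O(\Lambda\rho/\om)$ on $L^2$. So the first term in \eqref{near} has quadratic mean $O(\Lambda^C(\om\rho)^{-1}/W_\om)$. Take $\Lambda=(\om\rho)^{2\delta_1}$ with $\delta_1$ small. Then on every Whitney ball $W_\om z_\om$ is the sum of a function which is $O((\om\rho)^{-\delta_1})$ and a function with quadratic mean $O((\om\rho)^{-7/8})$. Insert this in \eqref{para} and use \eqref{near} once more:
\begin{gather*}
W_\om|z_\om|\ls\Lambda^{-1/2}+\Lambda^C\big((\om\rho)^{-\delta_1}+(\om\rho)^{1/2-7/8}\big).
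\end{gather*}
Taking for $\Lambda$ a smaller power of $\om\rho$ proves \eqref{gain}.
\end{proof}

\section{Weighted Estimates}

We need two facts about free waves. The first is a form of the known description of nonradiative free waves, see \cite{klls,cl}. Let $P_\ell$ be the Legendre polynomials and $r=|x|$.

\begin{lemma}\label{free}
Let $\Box z=0$ in $\{r>R+\theta|t|\}$, where $R\ge0$ and $0\le\theta<1$. Suppose $|\p^\alpha z|\ls r^{-\eta-|\alpha|}$ for large $r$, with $\eta>0$. Then the component $z_\ell$ of $z$ along a spherical harmonic of degree $\ell$ is a linear combination of
\begin{gather*}
\p_t^m\big(r^{-1}P_\ell(t/r)\big)=r^{-m-1}P_\ell^{(m)}(t/r),\qquad0\le m\le\ell.
\end{gather*}
\end{lemma}
\begin{proof}
The function $y=(\p_r+\frac1r)\cdots(\p_r+\frac\ell r)(rz_\ell)$ solves $y_{tt}=y_{rr}$. Its gradient tends to zero along outgoing characteristics, so it is constant. Hence $rz_\ell=\sum_{0\le2i\le\ell}c_i(t)r^{2i-\ell}$. The equation says that $c_{i+1}$ is a nonzero multiple of $c_i''$, and that the last $c_i$ is affine. Thus $c_0$ is a polynomial which determines $z_\ell$. By the decay its degree is at most $\ell$.
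\end{proof}

By Holmgren's theorem \cite{hor}, a free wave which vanishes near a timelike segment vanishes in the double cone of that segment, if it is defined there. So a free wave on $\R^4\setminus L$ which vanishes for $r>\beta_*|t|$ is zero. The same holds off finitely many parallel timelike lines, if the wave vanishes outside a cylinder around them.

\begin{lemma}\label{liou}
Let $\Box z=0$ off finitely many lines $x=y_i$. Suppose that, uniformly in $t$, $|z|\ls|x-y_i|^{-b_i}$ near $y_i$ and $|\p^\alpha z|\ls r^{-b-|\alpha|}$ for large $r$, where $b,b_i>0$. If $b>\sum b_i$, or if there is only one line and $b_1\le b\notin{\mathbb Z}$, then $z=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{free} and Holmgren's theorem, $\p_tz=0$. So $z=\sum Y_i(\p)|x-y_i|^{-1}$, with $Y_i$ harmonic polynomials of degree at most $b_i-1$. The case of one line is now clear. In general $\sum Y_i(\p)\delta_{y_i}$ annihilates $f(\xi\cdot x)$ whenever $\xi\in{\mathbb C}^3$, $\xi\cdot\xi=0$ and $\deg f<b-1$. Hermite interpolation shows that each $Y_i$ vanishes on $\{\xi\cdot\xi=0\}$. Hence $Y_i=0$.
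\end{proof}

We write $z\in\cS^\gamma$ if $|\p^\alpha z|\ls\X^{-\gamma-|\alpha|}$ in each closed cone which meets $L$ only at $0$.

\begin{prop}\label{decay}
There is $\eps>0$ such that $|\p^\alpha u|\ls\X^{1-\eps}\rho^{-3/2-|\alpha|}$. In particular $u\in\cS^{1/2+\eps}$.
\end{prop}
\begin{proof}
Let $\lambda(t)=\sup\{r:r^{1/2}\|e^{r^2\Delta}u(t)\|_\infty\ge\eta\}$. If $\eta$ is small, the refined Sobolev inequality shows that $\lambda(t_n)\approx\max_i\lambda_{i,n}$ along every sequence as in Theorem \ref{res}. In particular $\lambda(t)=o(|t|)$.

Given an integer $\tau_1\ge1$, choose integers $\tau_{k+1}>(1+\tau_1+\dots+\tau_k)E_0/m_0$. Let $\tau=\sum_{k<N}\tau_k$ and $0<\eps\le1/4\tau$. Suppose that
\begin{gather*}
\Lambda(X)=\max(a\X,A\X^{1-\eps}),\qquad a>0,\quad A\ge1,
\end{gather*}
satisfies $\lambda(t)\le2\Lambda(t,0)$ for $|t|\ge T_0$. We claim that, uniformly in $a$, $A$ and $\eps$,
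\begin{gather}
w|u|\ls1,\qquad w=\rho^{1/2}\prod_{k<N}\max(1,\rho_k/\Lambda)^{\tau_k}.\label{wt}
\end{gather}
The supremum of $w|u|$ is finite by Lemma \ref{point}. Suppose it tends to infinity along a sequence of weights, and is attained up to a factor $2$ at $X_n$. Then $\rho(X_n)/\Lambda(X_n)\to\infty$, so no profile has a scale as large as $\rho(X_n)$. Rescale $u/u(X_n)$ by the factor $\rho(X_n)$. By Proposition \ref{smooth}, a subsequence converges, away from the lines of concentration, to a free wave $z\neq0$.

If $\rho(X_n)\approx\langle X_n\rangle$ we rescale about the origin. Then $z$ is defined off $L$. In $\{r>\beta_*|t|\}$ it is a symbol of order $-1/2$ at infinity, and it is $O(|X|^{-3/4})$ at the origin. Lemma \ref{free} gives $z=0$.

Otherwise we rescale about $X_n$ and pass to the rest frame. Then $z$ is defined off the lines through the atoms of $\mu$ in Lemma \ref{transport}. Let $k_0$ be the largest index with $\rho_{k_0}(X_n)=O(\rho(X_n))$. Let $k_i$ be the largest index such that $\eps_{k_i}$ does not exceed the mass of the $i$-th atom. The bounds in Lemma \ref{liou} hold with
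\begin{gather*}
b=\tfrac12+\sum_{k\le k_0}\tau_k,\qquad b_i=\tfrac12+\sum_{k\le\min(k_i,k_0)}\tau_k.
\end{gather*}
If there are two or more atoms, then $k_0>k_i$ for all $i$, and so $b>\sum b_i$. In either case $z=0$. This contradiction proves \eqref{wt}.

Suppose now that $f(T)=\max_\pm\lambda(\pm T)/T$ is not $O(T^{-\eps})$ for any $\eps>0$. Take $\eps_n\to0$, and let $T_n$ nearly maximize $f(T)\min(T,R_n)^{\eps_n}$, with $R_n$ sufficiently large. Then $T_n\to\infty$, and \eqref{wt} applies with $a=f(T_n)$ and $A=aT_n^{\eps_n}$. So a profile of largest scale at the times $\pm T_n$ is $O(|x|^{-\tau_1})$ for every $\tau_1$. The Kelvin transform of $Q^i$ is then an analytic function which vanishes to infinite order, and this is impossible.

Thus $\lambda(t)\ls|t|^{1-\eps}$ for small $\eps$. Apply \eqref{wt} and Proposition \ref{smooth} with $\tau_1=1$, and let $a\to0$.
\end{proof}

We say that $u$ has width $\alpha<1$ if, in Theorem \ref{res}, we always have $\lambda_{i,n}+|y_{i,n}-\beta^it_n|=O(|t_n|^{\alpha'})$ for every $\alpha'>\alpha$. Then on $\{d\ge\X^{\alpha'}\}$ we have $\rho\approx d$, and $d^{1/2}u\to0$ at infinity.

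\begin{lemma}\label{neck}
Let $u$ have width $\alpha<\alpha'<1$, and let $z\in\cS^\gamma$ be as in \eqref{zs}. Let $w=\X^\gamma(\rho/\X)^{b}$, where $b=b_j$ at the points closest to $L_j$, and $p\le b_j\notin{\mathbb Z}$. If $wz$ is bounded on $\{d\le\X^{\alpha'}\}$, then it is bounded on $\R^4$.
\end{lemma}
\begin{proof}
The weights $w_n=w(1+|X|/n)^{-M}$, with $M$ large, satisfy the conditions of Proposition \ref{smooth} uniformly. If $\sup w_n|z|\to\infty$, it is nearly attained at points $X_n\to\infty$ with $\X^{\alpha'}\le d=o(\X)$. Rescaling as above gives a nonzero free wave off one line which is $O(r^{-b_j})$. This contradicts Lemma \ref{liou}.
\end{proof}

\section{Energy Estimates}

Next we bound the width.

\begin{prop}\label{width}
(a) If $u\in\cS^\gamma$ with $\gamma>1/2$, then $u$ has width $\max(\frac32-\gamma,0)$.

(b) If $u-S\in\cS^\gamma$ for all $\gamma<2$, then $u$ has width $0$.

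In case (b), and in case (a) with $\gamma\ge3/2$, we have for small $\delta$
\begin{gather}
\int_{T<|t_1|<2T,\ r_1<\delta|t_1|}|\p_{t_1}u|^2dX\ls T^{-1/2}.\label{kin}
\end{gather}
\end{prop}
\begin{proof}
We work near the future half of one of the lines, in its rest frame, with signature $(-+++)$. The past half is treated in the same way. For a compactly supported vector field $Y$, integration by parts gives
\begin{gather*}
{\mathcal Q}(f):=\int\Box f\,(Yf+\tfrac16f\dive Y)=\int\p_\mu f\p_\nu f\,\p^\mu Y^\nu-\tfrac13\p^\mu f\p_\mu f\dive Y+\tfrac1{12}f^2\Box\dive Y.
\end{gather*}
The left side vanishes if $f$ solves \eqref{eq}. Put $z=u$ in case (a), and $z=u-S$ in case (b).

Let $T$ be large, $s=t+T$, $\tau=(s^2-r^2)^{1/2}$ and $n=(s\p_t+x\cdot\nabla)/\tau$. Choose $\varphi(t)\geq0$ with $\varphi=0$ for $t\le1$, $\varphi'=1$ on $[2,T/2]$, and $\varphi'=0$ for $t\ge4T$. For $t\ge2$ we require $\varphi''\le0$ and $|\varphi^{(j)}|\ls T^{1-j}$, and on $[T,2T]$ we require $\varphi''\le-c/T$. Take
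\begin{gather*}
Y=\chi\cdot\Big(\varphi\,(n-\p_t)+\frac{\varphi'}{2s}r^2\p_t\Big),
\end{gather*}
where $\chi(x/t)$ equals $1$ for $r\le\delta t$ and $0$ for $r\ge2\delta t$. A further cutoff at a time tending to infinity produces an error which tends to zero, by Theorem \ref{res}, since $|n-\p_t|\ls r/t$.

We have $\p^\mu n^\nu=(g^{\mu\nu}+n^\mu n^\nu)/\tau$, and the two terms in $z_t\,x\cdot\nabla z$ cancel to leading order. After integrating $\varphi\,z\,nz/\tau^2$ by parts we obtain
\begin{gather}
{\mathcal Q}(z)=\int\chi\frac\varphi\tau\Big(nz+\frac z{2\tau}\Big)^2-\int\chi\frac{\varphi''}{6s}r^2(2z_t^2+|\nabla z|^2)+{\mathcal E}_1+{\mathcal E}_2+O(T^{-1}).\label{mor}
\end{gather}
Here ${\mathcal E}_1$ contains the derivatives of $\chi$, and
\begin{gather*}
|{\mathcal E}_2|\ls\int_{t<4T}\chi\,(r^3T^{-3}|\p z|^2+r^2T^{-4}z^2).
\end{gather*}
For $t\approx T'$, $Y$ is a symbol of size $\min(T,T')^2/T$. So $T|{\mathcal E}_1|\ls\Phi(T)$, where
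\begin{gather*}
\Phi(T)=\sum_{T'\ge1\text{ dyadic}}\min(T,T')^2\,T'^{\,1-2\gamma}.
\end{gather*}
Set
\begin{gather*}
M(T)=T^{-1}\int_{T<t<2T}\chi r^2|\p z|^2,\qquad K(T)=\int_{T<t<2T}\chi z_t^2.
\end{gather*}
By Hardy's inequality, $\int\chi z^2dx\ls\int\chi r^2|\nabla z|^2dx$ up to terms like those in ${\mathcal E}_1$. Therefore
\begin{gather}
M(T)+TK(T)\le C\delta\sup_{T'\le4T}M(T')+C_\delta\big(\Phi(T)+T|{\mathcal Q}(z)|\big).\label{iter}
\end{gather}
Since $M(T)\ls T^2$, the first term is removed by iteration when $\delta$ is small. In case (a), ${\mathcal Q}(z)=0$, and so
\begin{gather}
M(T)+TK(T)\ls T^{2\alpha}\label{MK}
\end{gather}
for every $\alpha>\max(\frac32-\gamma,0)$.

We claim that \eqref{MK} implies width $\alpha$. If not, there are times $T=T_n$ and radii $T^\alpha\ll R\ll T$ with the following property. For each profile of the velocity $\beta$ under consideration, $(\lambda_{i,n}+|y_{i,n}-\beta T|)/R$ tends to $0$ or to $\infty$, and for at least one it tends to $\infty$. Cut off the rest frame energy current to $R\ls r\ls\delta t$, and integrate it over time slices of the original frame. At time $T$ the result is bounded below by a positive constant. During a time of order $T$ it changes by
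\begin{gather*}
O\Big(R^{-1}\int\|u_t\|_{L^2(r\ls R)}dt\Big)+o(1)=O(T^\alpha/R)+o(1).
\end{gather*}
But its time average is at most $O(T^{2\alpha}/R^2)+o(1)$. The contributions of $S$ to these bounds are $o(1)$. This contradiction proves the claim, and (a).

In case (b), $u$ has width $\alpha_0\le1/2$ by (a). Let $\alpha'$ be slightly larger than $\alpha_0$. Lemma \ref{neck}, with $b<2$ close to $2$, gives $|z|\ls\X^{\alpha'(b-1/2)}\rho^{-b}$. Together with $|z|\ls\rho^{-1/2}$ and Lemma \ref{geom}(b), this yields
\begin{gather*}
\int\chi|z|\langle x\rangle^{-1}dx\ls t^{3\alpha_0/2+\eta}\quad\text{for every }\eta>0.
\end{gather*}
Since ${\mathcal Q}(u)={\mathcal Q}(S)=0$, we have ${\mathcal Q}(z)=-\int z(\Box{\mathcal L}S+{\mathcal L}^*\Box S)$, where ${\mathcal L}=Y+\frac16\dive Y$. For $t\approx T'$,
\begin{gather*}
|\Box{\mathcal L}S+{\mathcal L}^*\Box S|\ls\min(T,T')^2\,T^{-1}T'^{\,-3}\langle x\rangle^{-1}.
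\end{gather*}
Away from $L_1$ this is immediate. Near $L_1$, $Y$ equals $(\varphi/s)x\cdot\nabla$ up to terms of relative size $O(r^2/T'^2)\p_t+O(r^3/T'^3)\nabla$, and these satisfy the bound. The main term gives $(\varphi/s)''(x\cdot\nabla+\frac12)S$, which also satisfies it.

So \eqref{iter} gives \eqref{MK} for every $\alpha>3\alpha_0/4$. Iterating proves (b). Finally \eqref{kin} follows from \eqref{MK}.
\end{proof}

\section{Asymptotic Expansions}

We write $z\in\A^\gamma$ if, for some $\theta<1$,
\begin{gather*}
|\p^\alpha z|\le C_\alpha\X^{-\gamma-|\alpha|}(\X/d)^{N_\alpha}\quad\text{for }d\ge\X^\theta.
\end{gather*}
Let $\A^{\gamma+}=\bigcup_{\gamma'>\gamma}\A^{\gamma'}$. By Propositions \ref{decay} and \ref{width}, $u\in\A^{\frac12+}$.

For $m\ge0$ let $\cH_m$ be the space of smooth free waves on $\R^4\setminus L$ which are homogeneous of degree $-m-1$ and belong to $\A^{m+1}$. We shall use the following fact. If a homogeneous distribution is smooth in $\{r\ge\beta_*|t|\}\setminus0$, then its Fourier transform is smooth near the light cone minus the origin. Let $(\om_j,\xi_j)$ be the variables dual to $(t_j,x_j)$.

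\begin{lemma}\label{class}
Every $H\in\cH_m$ is a finite sum of terms
\begin{gather}
Y(\p_{x_j})\frac{(t_j-r_j)^{\kappa-m}+(t_j+r_j)^{\kappa-m}}{r_j},\label{mult}
\end{gather}
where $Y$ is a homogeneous harmonic polynomial of degree $\kappa$. If only one line occurs, then $\kappa\ge m$ in every term. On the future light cone $H=\sum c_j$, where $t_j^{m+1}c_j$ is a polynomial in $x_j/t_j$. Its degree is at most $\kappa_j(H)$, the largest $\kappa$ which occurs on $L_j$.
\end{lemma}
\begin{proof}
Extend $H$ as a distribution. After changing it on $L$, $\Box H$ is a sum of terms $a^\pm(t_j)_\pm^{\kappa-m}Y(\p)\delta(x_j)$ and a distribution supported at the origin. Its Fourier transform vanishes on the light cone.

A term with $\kappa\ge m$ produces a pole along the complex conic $\om_j=0$, and a term with $\kappa<m$ produces a logarithm. These conics are distinct, so the singularities must cancel between the two halves of each line. Hence the sources are multiples of $t_j^{\kappa-m}Y(\p)\delta(x_j)$, taken as principal values when $\kappa<m$. What remains on the cone is $\operatorname{sgn}(\om)P+P'$, where the polynomial $P$ comes from the terms with $\kappa<m$ and the polynomial $P'$ from the origin. So $P$ and $P'$ vanish on the cone. For a single line this excludes $\kappa<m$.

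It follows that the retarded and advanced potentials of the terms with $\kappa<m$ have the same sum. So the sum of the potentials \eqref{mult} belongs to $\cH_m$. Its difference with $H$ has, up to a polynomial, a Fourier transform which is supported on the cone and smooth there away from $0$. Since this difference decays, it vanishes. For the last assertion use the advanced potentials when $\kappa<m$.
\end{proof}

By Lemma \ref{free}, for $r>\beta_*|t|$ we have
\begin{gather}
H=\sum_{\ell\ge m}H_\ell(x/r)\,r^{-m-1}P_\ell^{(m)}(t/r),\label{harm}
\end{gather}
with $H_\ell$ a spherical harmonic of degree $\ell$.

Let $\psi$ be a distributional free wave, homogeneous of degree $n-1$ and supported in $\{r\ge|t|\}$. Let $\chi$ vanish near $0$ and equal $1$ near infinity. For $H'\in\cH_n$, and $F$ smooth off $L$ and homogeneous of degree $-n-3$, put
\begin{gather*}
\{H',\psi\}=\int\psi\,[\Box,\chi]H'\,dX,\qquad\langle F,\psi\rangle=\int\psi F\,(X\cdot\p\chi)\,dX.
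\end{gather*}
Neither depends on $\chi$. Let $H''$ be smooth off $L$ and homogeneous of degree $-n-1$. Testing against $(\chi(X)-\chi(X/\lambda))\psi$ shows that
\begin{gather}
\Box(H''+H'\log|X|)=F\quad\Longrightarrow\quad\{H',\psi\}=\langle F,\psi\rangle.\label{pair}
\end{gather}

Let $If(s)=\int_{-1}^sf$. For a spherical harmonic $Y$ of degree $\ell\ge n$ we may take
\begin{gather*}
\psi_Y=Y(x/r)\,r^{n-1}(I^nP_\ell)(t/r)\,1_{|t|<r}.
\end{gather*}
It is a free wave because $2\pi\p_t^n\psi_Y=\int_{S^2}\delta(t-x\cdot\theta)Y(\theta)d\theta$. Moving $\p_t^n$ from $H'$ to $\psi_Y$ and taking $\chi=\chi(r)$, we find
\begin{gather}
\{H',\psi_Y\}=2(-1)^n\int_{S^2}H'_\ell Y.\label{nondeg}
\end{gather}
In particular $F=0$ forces $H'=0$ in \eqref{pair}.

\begin{prop}\label{exp}
Let $z\in\A^\gamma$, $0<\gamma<\gamma'$.

(a) If $\Box z\in\A^{\gamma'+2}$, then $z$ is a sum of elements of $\cH_m$, $\gamma\le m+1<\gamma'$, and a remainder which is in $\A^{\gamma''}$ for all $\gamma''<\gamma'$.

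(b) Let $F\in\A^{n+3}$ be homogeneous of degree $-n-3$, with $n+1>\gamma$. If $\Box z-F\in\A^{(n+3)+}$, then there is $H'\in\cH_n$ such that $\{H',\psi\}=\langle F,\psi\rangle$ for all $\psi$.
\end{prop}
\begin{proof}
In (b) take $\gamma'$ slightly larger than $n+1$. Cut $z$ off so that it vanishes for $d\le\X^\theta$. This does not affect the hypotheses, because there $\X$ is bounded by a power of $\X/d$. For $\operatorname{Re}s\ll0$,
\begin{gather*}
Z(s)=\int_0^\infty\lambda^{s-1}z(\lambda\,\cdot)\,d\lambda
\end{gather*}
is a distribution on $\R^4\setminus0$, homogeneous of degree $-s$. On test functions vanishing to a high order on $L$, $\Box Z(s)$ continues to $\operatorname{Re}s<\gamma'$. Its only pole is in case (b), at $n+1$, with residue $-F$. Subtract Taylor polynomials from the test functions, and change $Z$ on $L$. We get
\begin{gather*}
\Box Z(s)=\Psi(s)+\sum_{j,Y,\pm}a^\pm_{jY}(s)\,(t_j)_\pm^{1+\deg Y-s}\,Y(\p)\delta(x_j).
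\end{gather*}
The sum is finite. The distribution $\Psi$ is homogeneous, smooth off $L$, and meromorphic for $\operatorname{Re}s<\gamma'$ with polynomial growth in vertical strips.

The Fourier transform of the right side vanishes on both halves of the light cone. There the sum becomes a combination of the functions $Y(\xi_j)|\om_j|^{s-2-\deg Y}$. For $s\notin{\mathbb Z}$ these are linearly independent, since they branch along distinct conics, and their coefficients on the two halves determine $a^\pm_{jY}$. As $|\operatorname{Im}s|\to\infty$, those with different $j$ become orthogonal on the sphere, by the Riemann--Lebesgue lemma. Hence the $a^\pm_{jY}$ continue meromorphically to $\operatorname{Re}s<\gamma'$, with poles only at integers and with polynomial growth. Dividing by the symbol of $\Box$ gives the same for $Z(s)$. Its Laurent coefficients are smooth off $L$, with at most polynomial growth at $L$.

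Now invert the Mellin transform and shift the contour. Off $L$, $z(\lambda\,\cdot)$ is the sum of the residues and a remainder which is $O(\lambda^{-\gamma''})$ in a fixed distribution norm. Interpolation with the bounds for $z\in\A^\gamma$, on balls of radius $d/2$, puts the remainder in $\A^{\gamma''}$ for every $\gamma''<\gamma'$.

The residue at $m+1$ is a polynomial in $\log|X|$ with homogeneous coefficients. It solves the free equation, or in (b), for $m=n$, the equation with source $F$. Apply powers of $X\cdot\p+m+1$ to it, and use \eqref{pair} and \eqref{nondeg}. Its degree in $\log|X|$ must be zero in the first case and at most one in the second. Now \eqref{pair} gives (b).
\end{proof}

The orders $\kappa_j$ will be bounded as follows. Suppose $z-H\in\A^{(m+1)+}$ with $H\in\cH_m$. Then
\begin{gather}
|z|\ls\X^{-\gamma}(\X/\rho)^{b}\text{ near }L_j\text{ for all }\gamma<m+1\quad\Longrightarrow\quad\kappa_j(H)+1\le b.\label{order}
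\end{gather}
To see this compare the two sides where $r_j=|t_j|^{1-\eta}$. For small $\eta$ the term of $H$ with $\kappa=\kappa_j$ dominates there.

\section{Interaction Of Multipoles}

In this section we show that the conclusion of Proposition \ref{exp}(b) fails for the sources which couple two lines. We use the rest frame of $L_1$.

Let $Q_\ell$ now denote the Legendre functions of the second kind, and $\Pi_m(\ell)=\prod_{i<m}(\ell(\ell+1)-i(i+1))$. Let $H\in\cH_m$. Its value on the cone at $(1,\theta)$ is a constant times $\sum\Pi_m(\ell)H_\ell(\theta)$. The term $c_1$ of Lemma \ref{class} contains finitely many harmonics. For $j\neq1$ use polar coordinates $(\vartheta,\phi)$ about $\beta_j$, and put $a=1/|\beta_j|$. Differentiating Heine's formula gives
\begin{gather*}
\frac{\sin^\mu\vartheta}{(a-\cos\vartheta)^{\mu+\nu+1}}=c\sum_\ell(2\ell+1)Q_\ell^{(\nu)}(a)P_\ell^\mu(\cos\vartheta).
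\end{gather*}
So $c_j$ contributes to $H_\ell$ a sum of terms $(2\ell+1)f(\ell)e^{\pm i\mu\phi}P^\mu_\ell(\cos\vartheta)$, with $0\le\mu\le\kappa_j$. Here $f$ is a combination of $Q_\ell^{(\nu)}(a)/\Pi_m(\ell)$, $m\le\nu\le m+\kappa_j-\mu$. Equivalently, $f$ is a combination of
\begin{gather}
Q_\ell^{(-\nu)}(a),\qquad m-\kappa_j+\mu\le\nu\le m,\label{coef}
\end{gather}
where for $\nu>0$, $Q_\ell^{(-\nu)}=(a^2-1)^\nu Q_\ell^{(\nu)}/\Pi_\nu(\ell)$ is an iterated primitive of $Q_\ell$. Summing Heine's formula again, we see that
\begin{gather}
\sum_\ell H_\ell(\theta)=R_0(\theta)+\sum_jR_j(\theta)\log(1-\beta_j\cdot\theta),\quad\text{with $R_0,R_j$ rational.}\label{elem}
\end{gather}

\begin{lemma}\label{indep}
The sequences $Q_\ell(a)$, $Q'_\ell(a)$, for finitely many $a>1$, are linearly independent over ${\mathbb C}(\ell)$. This remains true if $\ell$ is restricted to large integers of one parity.
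\end{lemma}
\begin{proof}
We have $Q_\ell(a)\sim\lambda^{-\ell}\ell^{-1/2}(c+c'/\ell+\cdots)$, with $\lambda=a+\sqrt{a^2-1}$. Consider the smallest $a$ in a nontrivial relation. Then $Q_{\ell+1}(a)/Q_\ell(a)$ has the same asymptotic series as a rational function $g$. So
\begin{gather*}
(\ell+1)g(\ell)+\ell/g(\ell-1)=(2\ell+1)a,\qquad\lambda g(\ell)=1-1/(2\ell)+\cdots.
\end{gather*}
By the first identity, the non-integer zeros and poles of $g$ come in pairs $\ell_0-1,\ell_0$, with equal multiplicities. So the coefficient of $1/\ell$ in $\lambda g$ is an integer, which contradicts the second.
\end{proof}

\begin{prop}\label{obsA}
Let $P\ne0$ be a homogeneous harmonic polynomial of degree $k$, and $V=(P(x)/r^{2k+1})^4$. Let $H\in\cH_m$ be real, with $\kappa_j(H)\le m$ for $j\ne1$, and put $n=m+4k+2$. If there is $H'\in\cH_n$ such that $\{H',\psi\}=\langle VH,\psi\rangle$ for all $\psi$, then $H$ is singular only on $L_1$.
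\end{prop}
\begin{proof}
Let $q=4k+2$, and let $\pi_\ell$ project onto harmonics of degree $\ell$. By \eqref{harm} and \eqref{nondeg}, for large $\ell$,
\begin{gather}
2H'_\ell=\sum_{|i|\le4k,\ i\text{ even}}B_i(\ell)\,\pi_\ell(P^4H_{\ell+i}),\label{band}\\
B_i(\ell)=\int_{-1}^1P_{\ell+i}\,I^qP_\ell=\frac{2(-1)^{(q-i)/2}\binom q{(q-i)/2}}{\prod_{h=0}^q(2\ell+i+1+q-2h)}.\notag
\end{gather}
The last formula follows by induction from $(2\ell+1)IP_\ell=P_{\ell+1}-P_{\ell-1}$.

Normalized harmonics with bounded azimuthal numbers about different axes become orthogonal as $\ell\to\infty$. So \eqref{band} holds separately for each axis. On one axis, opposite velocities differ by a factor $(-1)^\ell$. Hence, by Lemma \ref{indep}, \eqref{band} holds separately for the contribution of each $L_j$, $j\neq1$.

Write each coefficient in the form $g_1(\ell)Q_\ell(a)+g_2(\ell)Q'_\ell(a)$, with $g_1,g_2$ rational. For \eqref{coef}, Legendre's equation shows that $g_1,g_2$ are even under $\ell\mapsto-\ell-1$. This reflection exchanges the recurrences which raise and lower $\ell$. That is true for $Q_\ell$, and for multiplication by $\cos\vartheta$ and $e^{\pm i\phi}\sin\vartheta$. But $B_i(-\ell-1)=-B_{-i}(\ell)$. So the left side of \eqref{band} is even and the right side is odd. Therefore both vanish.

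Suppose $c_j\ne0$ for some $j\ne1$. Let $\mu\ge0$ be its largest azimuthal number, and $f$ the corresponding coefficient. By \eqref{coef},
\begin{gather*}
f(\ell)=\sum_{\nu=\mu}^{\nu_0}\alpha_\nu Q_\ell^{(\nu)}(a)/\Pi_\nu(\ell),\qquad\alpha_{\nu_0}\ne0.
\end{gather*}
The part of $P^4$ with the largest azimuthal number $\mu'$ is $(e^{i\phi}\sin\vartheta)^{\mu'}$ times a polynomial of exact degree $4k-\mu'$ in $\cos\vartheta$. The component $\mu+\mu'$ of the right side of \eqref{band} gives an identity of meromorphic functions,
\begin{gather*}
\sum_iB_i(\ell)A_i(\ell)f(\ell+i)=0.
\end{gather*}
The $A_i$ are rational, and regular for $\ell\ge4k$. The function $A_{-4k}$ is a product of raising coefficients. It does not vanish if $\ell-4k$ is $1/2$ or an integer $\ge\mu$. Also $Q_\ell^{(\nu)}(a)\ne0$ for $\ell\ge0$.

If $\nu_0>\mu$, take $\ell=4k+\nu_0-1$. The term $i=-4k$ has a pole, coming from $f$, and the others are regular. If $\nu_0=\mu$, take $\ell=4k+\frac12$. The term $i=-4k$ has a pole, coming from $B_{-4k}$, and again the others are regular. Both are impossible.

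So $H$ contains finitely many harmonics. By \eqref{harm} and Holmgren's theorem it is singular only on $L_1$.
\end{proof}

By Lemma \ref{class}, if $k\le1$ and $H\in\cH_k$ has $\kappa_j(H)\le k$ for all $j$, then $H=\sum u_j$, where
\begin{gather}
u_j=\frac{c_j}{r_j}\quad(k=0),\qquad u_j=\frac{p_j\cdot x_j}{r_j^3}+\frac{c_jt_j}{r_j(t^2-r^2)}\quad(k=1),\label{low}
\end{gather}
and now $c_j\in\R$, $p_j\in\R^3$.

\begin{prop}\label{obsB}
Suppose that at least two of the terms \eqref{low} are nonzero. Let $F=H^5$ and $n=5k+2$. Then no $H'\in\cH_n$ satisfies $\{H',\psi\}=\langle F,\psi\rangle$ for all $\psi$.
\end{prop}
\begin{proof}
Suppose there is such an $H'$. Assume that $u_1,u_2\ne0$, and keep only the nonzero $u_j$. With $x=(x^1,x^2,x^3)$ put $X_{11}=t+x^3$, $X_{22}=t-x^3$, $X_{12}=x^1+ix^2$ and $X_{21}=x^1-ix^2$. Then
\begin{gather*}
2h_jt_j=X_{22}+(|a_j|^2+h_j^2)X_{11}-a_jX_{12}-\bar a_jX_{21},
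\end{gather*}
with $a_j\in{\mathbb C}$, $h_j>0$, $a_1=0$ and $h_1=1$. On the complex plane $\{X_{11}=1,\ X_{21}=s\}$ use the coordinates $b=X_{12}$ and $D=y^2=t^2-r^2$. There
\begin{gather}
4h_j^2r_j^2=\prod_\pm\big((y\pm h_j)^2+(b-\bar a_j)(s-a_j)\big).\label{conic}
\end{gather}
Let $\Sigma_s$ be the covering of $\{D\prod r_j^2\ne0\}$ on which all the $r_j$ are single valued. These surfaces form a locally trivial family outside a finite set of values of $s$. Define $\Sigma_s'$ in the same way, omitting $r_1$.

By \eqref{conic}, the conics $r_i^2=0$ and $r_j^2=0$ are transversal unless $s\in\{a_i,a_j\}$ or they meet on $D=0$. In ${\mathbb C}^4$ the corresponding cones meet in the hyperplanes $t_i=\pm t_j$. So three of them, or two of them and the light cone, have finitely many lines in common. After a generic rotation of $\R^3$ we therefore have the following. The $a_j$ are distinct. The family obtained by omitting $r_j$ is trivial near $s=a_j$. For $s=0$, the conics with $j\ne1$ cut the line $D=1$ at distinct points $b\ne0$.

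{\it Step 1. Rational periods.} The linear forms $\lambda=X_{11}-\sigma X_{21}-\bar\sigma X_{12}+|\sigma|^2X_{22}$ are null. Take $\psi=\p_\sigma^n\lambda_+^{n-1}=c(\p_\sigma\lambda)^n\delta(\lambda)$. Write $\lambda=\lambda_0(t-x\cdot\theta)$ and expand in harmonics of $\theta$. The operator $\p_\sigma^n\lambda_0^{n-1}$ kills those of degree less than $n$, and \eqref{nondeg} gives
\begin{gather*}
\langle F,\psi\rangle=c\,\p_\sigma^n\Big(\lambda_0^{n-1}\sum H'_\ell(\theta)\Big).
\end{gather*}
Both sides are real analytic. Regard $\sigma$ and $\bar\sigma$ as independent, and set $\bar\sigma=0$, $\sigma=1/s$, with $s$ large. By \eqref{elem}, the right side is a combination of $1$ and logarithms of linear functions of $s$, with rational coefficients. The left side is a multiple of $s^{n+1}\int_\Gamma F\,db\wedge dD$, where $\Gamma$ is the cylinder
\begin{gather*}
D=-s^2e^{2i\phi},\quad b=se^{2i\phi}+ve^{i\phi},\qquad v\in\R,\quad\phi\in\R/2\pi{\mathbb Z}.
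\end{gather*}
At its ends $F=O(b^{-5})$, and $F$ is single valued in $s$. Keep the ends fixed and continue $\Gamma$ around a simple loop about $a_2$. The change in $\Gamma$ is a compact cycle $\Gamma'$. Let ${\mathcal O}\subset H_2(\Sigma_s;{\mathbb Q})$ be the span of its monodromy orbit. The integral of $F\,db\wedge dD$ over any element of ${\mathcal O}$ is rational in $s$. So if $M$ is the monodromy about $s=0$,
\begin{gather}
\int_{(M-1)^l\Gamma''}F\,db\wedge dD=0\quad\text{for }\Gamma''\in{\mathcal O},\ l\ge1.\label{zero}
\end{gather}

{\it Step 2. The part of $F$ which is odd in $r_1$.} It has no residue along the ramification curve $r_1=0$, so we may fill this curve in. We show that $M$ is then unipotent, so that this part does not contribute to \eqref{zero} for large $l$. Put $p=t+r_1$ and $q=t-r_1$. Then $pq=D$ and $(p-1)(q-1)=-sb$. Cut the surface into three pieces, with $C$ large and $\delta$ small.

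The piece $|b|\ge C(1+|D|)$ is a union of copies of a region in the $(p,q)$ plane which depends only on $|s|$. The part of the rest with $|D-1|\ge\delta$ consists of two copies of a part of the trivial family $\Sigma_s'$. The remaining piece is fibered in annuli over a punctured $b$-disc. It retracts onto $\{|p-1|=|q-1|\}$, where a turn of $s$ is realized by a full turn of $p-1$. Thus $M$ acts trivially on the homology of the pieces and of their intersections. By the Mayer--Vietoris sequence it is unipotent.

{\it Step 3. The even part.} This is $5u_1^4U+10u_1^2U^3+U^5$, where $U=\sum_{j\ne1}u_j$. It is meromorphic on $\Sigma_s'$. Since $\Sigma'_s$ has trivial monodromy at $0$, the image of $(M-1)\Gamma''$ in $\Sigma_s'\setminus\{r_1^2=0\}$ is the Leray tube over a cycle in $\{r_1^2=0\}$. That curve is parametrized by $b=-\zeta^2$, $y=1+\sqrt s\,\zeta$. Its branch points converge in the $\zeta$ plane to distinct nonzero limits. So after one more application of $M-1$, the cycle can be taken in a bounded part of the $\zeta$ plane.

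In the coordinates $(b,\zeta)$ we have $r_1^2=s(b+\zeta^2)(1+O(\sqrt s))$. The point $X$ tends to $(1,b\xi)$, where $\xi=(1,-i,0)/2$. Let $\kappa=\kappa_1(H)$. Then $r_1^{2\kappa+1}u_1\to cb^\kappa$, and $c\ne0$ for a generic rotation. The leading term of \eqref{zero} has order $s^{-4\kappa-3/2}$ and comes from $5u_1^4U$ alone. Take the residue in $b$ and integrate by parts. Its coefficient is a nonzero multiple of
\begin{gather}
\oint\p_b^{4\kappa+1}(b^{4\kappa}U)\big|_{b=-\zeta^2}\,d\zeta=c'\oint U(1,-\zeta^2\xi)\frac{d\zeta}{\zeta^2},\qquad c'\ne0.\label{period}
\end{gather}
For $j\ne1,2$, the image of $\Gamma'$ in the surface defined by $r_1$ and $r_j$ alone is zero, because that family is trivial near $a_2$. So only $u_2$ contributes to \eqref{period}.

{\it Step 4. All cycles occur.} Adjoining $r_2$ to $\{r_1^2=0\}$ gives an elliptic curve $E_s$, and $M=-1$ on $H_1(E_s)$. As $s\to a_2$ its four branch points collide in pairs. So its modulus is not constant, and the monodromy group acts irreducibly on $H_1(E_s;{\mathbb Q})$. The classes whose tubes come from ${\mathcal O}$ form an invariant subspace. To see that it is not zero, integrate the test function $r_1^{-2}r_2^{-1}$. Use
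\begin{gather*}
r_1^{-2}r_2^{-1}=\tfrac12\int_0^\infty v^{-1/2}(r_1^2+vr_2^2)^{-3/2}dv.
\end{gather*}
Up to a rational factor, its integral over $\Gamma$ is
\begin{gather*}
\int_0^\infty\frac{dv}{\sqrt{v(v+1)(v+e^\eta\varrho)(v+e^{-\eta}\varrho)}},\qquad\varrho=\frac{h_2s}{s-a_2},\quad\tanh\eta=|\beta_2|.
\end{gather*}
This behaves like $\varrho^{-1}\log\varrho$ as $\varrho\to+\infty$. Choose the loop of Step 1 along this path. Then the integral over $\Gamma'$ is a nonzero complete period of the last integrand. At $\varrho=0$ three branch points collide, and every such period is $\varrho^{-1/2}$ times a holomorphic function. It changes sign under $M$, whereas loops around punctures of $E_s$ give single valued functions. So the invariant subspace is all of $H_1(E_s;{\mathbb Q})$.

{\it Step 5. Conclusion.} By \eqref{zero} and \eqref{period}, all the periods of $u_2(1,-\zeta^2\xi)\zeta^{-2}d\zeta$ vanish. It has no residues, so it has a meromorphic primitive, which we take odd in $\zeta$ and in $r_2$. At $X=(1,b\xi)$ write $t_2=\gamma+v$, where $\gamma=\cosh\eta$ and $v=-\gamma b\,\beta_2\cdot\xi$. Then $r_2^2=t_2^2-1$, and
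\begin{gather*}
u_2=(v\p_v-\tfrac12)g,\qquad r_2g\in{\mathbb C}(v).
\end{gather*}
If $k=0$, $g$ has no poles and vanishes at infinity, so $u_2=0$.

If $k=1$, write $p_2\cdot x_2=\alpha_0+\alpha_1v$. Comparing poles gives $g=(g_0+g_1v)/r_2$, and
\begin{gather*}
\tfrac12(g_1v-g_0)r_2^2-v(g_0+g_1v)t_2=\alpha_0+\alpha_1v+c_2t_2r_2^2.
\end{gather*}
Hence $g_1=-2c_2$, $g_0=-2\gamma c_2$, $\alpha_1=2c_2$ and $\alpha_0=0$. The last equation says that $p_2\perp\beta_2$. The one before it then says that $(p_2+2\gamma c_2\beta_2)\cdot\xi=0$. As the rotation varies, $\xi$ spans ${\mathbb C}^3$. So $p_2=0$ and $c_2=0$, which contradicts $u_2\ne0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

If $u\in\A^\gamma$ with $\gamma>1/2$, then $\Box u\in\A^{5\gamma}$ and $5\gamma-2>\gamma$. So we can apply Proposition \ref{exp}(a) repeatedly. Either $u\in\A^\gamma$ for all $\gamma$, or
\begin{gather}
u-H^0\in\A^{(k+1)+},\qquad0\ne H^0\in\cH_k,\label{lead}
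\end{gather}
for some $k\ge0$. By \eqref{tail}, $u\notin\A^3$. Hence \eqref{lead} holds with $k\le1$.

By Proposition \ref{width}, $u$ has width $1/2$ if $k=0$, and width $0$ if $k\ge1$. Apply Lemma \ref{neck} to $u$, with $b=7/4$ in the first case and $b=k+3/2$ in the second. Its hypothesis follows from Lemma \ref{point}. By \eqref{order}, $\kappa_j(H^0)\le k$ for all $j$.

We have $\Box u-(H^0)^5\in\A^{(5k+5)+}$. So Propositions \ref{exp}(b) and \ref{obsB} show that $H^0$ is singular on one line only, which we call $L_1$. We pass to its rest frame. By Lemma \ref{class}, $H^0=P(x)/r^{2k+1}$ with $P$ harmonic. If $k=0$, choose the ground state $S$ with the same leading term; then $u-S\in\A^2$. In both cases Proposition \ref{width} shows that $u$ has width $0$ and satisfies \eqref{kin}.

Let $v=\p_tu\in\A^2$, so that $\Box v=5u^4v$. We claim that $v\in\A^\gamma$ for all $\gamma$. If not, Proposition \ref{exp}(a) gives
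\begin{gather*}
v-H\in\A^{(m+1)+},\qquad0\ne H\in\cH_m,\quad m\ge1.
\end{gather*}
We know that $|v|\ls\rho^{-3/2}$ and $|\p v|\ls\rho^{-5/2}$. Together with \eqref{kin}, this gives $|v|\ls\X^{-1/12}\rho^{-5/3}$ near $L_1$. So Lemma \ref{neck} applies to $v$, with $b_1=m+1-\frac1{20}$ and $b_j=m+\frac32$ for $j\ne1$. By \eqref{order}, all the terms of $H$ on $L_1$ have $\kappa<m$, and the others have $\kappa\le m$.

Since $\Box v-5(H^0)^4H\in\A^{(m+4k+5)+}$, Propositions \ref{exp}(b) and \ref{obsA} show that $H$ is singular only on $L_1$. But then $\kappa\ge m$ in every term, by Lemma \ref{class}. So $H=0$, and the claim is proved.

We now use the theorem of Alexakis, Schlue and Shao \cite[Section 2.1]{ass}, in the following form. Let $f=((r+2)^2-t^2)^{-1}$. Suppose that $v\in C^2$ and $\Box v=Vv$ in $\{0<f<c\}$, where $V=O(f^{1+\eta})$ for some $\eta>0$. Suppose also that $r^Mv$ and $r^M\p v$ are square integrable there for every $M$. Then $v=0$ in $\{0<f<c'\}$ for some $c'>0$. In our case $V=5u^4=O(f^2)$. So $v=0$ when $r$ is large and $|t|<r+1$.

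Let $\varphi=(r+\frac12)^2-t^2$. The set $\operatorname{supp}v\cap\{\varphi\ge\frac14\}$ is compact. If the maximum of $\varphi$ on it exceeds $\frac14$, it is attained where $r>0$. There the level set of $\varphi$ is timelike, and the Hessian of $\varphi$ is positive on its null tangent vectors. So the level set is strongly pseudoconvex, and H\"ormander's uniqueness theorem \cite[Chapter 28]{hor} gives a contradiction. Hence the Cauchy data of $v$ at $t=0$ vanish, and $v=0$. Thus $u$ is stationary in the rest frame of $L_1$. This proves Theorem \ref{main}. \qed

The restriction $k\le1$ was used only in Proposition \ref{obsB}, and the last two paragraphs also apply to $u$ itself. So a counterexample to Question \ref{quest} would have to satisfy \eqref{lead} with $k\ge2$, and with $H^0$ singular on at least two lines. We have not excluded this case.

\end{document}
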